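# Green functions on compact Kähler manifolds, and Monge–Ampère measures on hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every compact Kähler manifold of dimension at least two, every finitely supported measure of the right total mass is the Monge–Ampère measure of a quasi-plurisubharmonic function that is continuous off its poles. With one pole, every Lelong number below the Seshadri constant can be prescribed. This solves the existence problem for the Green functions of Coman and Guedj. In contrast, a volume form on a smooth hypersurface is never a Monge–Ampère measure, which answers a question of Phong.

## 1. Introduction

Let $(X,\omega)$ be a connected compact Kähler manifold of dimension $n\ge2$. Put $dd^c=\frac i\pi\partial\bar\partial$ and $\omega_u=\omega+dd^cu$. The equation $\omega_u^n=\mu$ is solvable whenever $\mu$ has the right mass and does not charge pluripolar sets, by work of Yau, Kołodziej and Guedj–Zeriahi [Y, K1, GZ]. For other measures, the survey [DGZ, §2.2] describes the problem as fully open. We settle its two basic test cases: points and hypersurfaces.

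### Points

Following Coman and Guedj [CG], a *Green function* is an $\omega$-psh function that is locally bounded off a finite set carrying its whole Monge–Ampère measure. The following was known.

- Coman and Guedj constructed Green functions on projective spaces, on products of them, and at special points of del Pezzo surfaces. A single isotropic pole $c\log|z|$ forces the Seshadri constant to be maximal, so it is not available in general.
- Phong and Sturm [PS] solved the equation on any $X$ with a sufficiently small atom plus a smooth density.
- For ample line bundles, Witt Nyström's embeddings [WN] allow almost all of the mass to be placed at one point.
- Qin [Q], building on Li and Xia's counterexample to the zero-mass conjecture [LX], obtained all Lelong numbers up to the Seshadri constant for rational classes on products of projective spaces. He also found a del Pezzo surface where the Seshadri constant is not attained.

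I know of no earlier existence theorem for general $X$, even in the projective case.

**Theorem A.** *Let $S=\{x_1,\dots,x_N\}\subset X$, and let $m_p>0$ satisfy $\sum m_p=\int_X\omega^n$. There is an $\omega$-psh function $G$, finite and continuous on $X\setminus S$ and equal to $-\infty$ on $S$, such that*
$$\omega_G^n=\sum_p m_p\,\delta_{x_p}.$$
*Moreover, let $\pi$ be the blow-up of $S$, with exceptional divisors $E_p$. Suppose that $\pi^*\{\omega\}-\sum\lambda_p'\{E_p\}$ is Kähler and $(\lambda'_p)^n<m_p$. Then any Lelong numbers $\nu(G,x_p)=\lambda_p\in[0,\lambda'_p)$ can be prescribed.*

The conditions that $\lambda_p^n\le m_p$ and that $\pi^*\{\omega\}-\sum\lambda_p\{E_p\}$ be nef are necessary, by Demailly's comparison and regularization theorems. If $(\lambda_p)$ satisfies them, Theorem A realizes $(t\lambda_p)$ for every $0\le t<1$. So only boundary values are left undecided.

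**Corollary.** *For every $x\in X$, the set of Lelong numbers of Green functions with the single pole $x$ is $[0,\varepsilon)$ or $[0,\varepsilon]$, where $\varepsilon$ is the Seshadri constant of $\{\omega\}$ at $x$.*

Both cases occur, by [Q].

### Hypersurfaces

Recall that $\varphi\in DMA(X,\omega)$ if the measures $\omega_{\varphi_j}^n$ have the same limit for all sequences of bounded $\omega$-psh functions $\varphi_j\downarrow\varphi$.

Phong asked whether the volume measure of a smooth anticanonical curve in the blow-up of $\mathbb P^2$ at a point equals $\omega_\varphi^2$ for such a $\varphi$ [DGZ, §2.2]. Åhag, Cegrell and Phạm [ÅCP] posed the local problem. They excluded solutions that are rotation invariant in the normal variables, or not identically $-\infty$ on the subvariety. In codimension one we remove these hypotheses.

**Theorem B.**

1. *Let $u$ belong to the Błocki–Cegrell domain of definition of $(dd^c\,\cdot)^n$ in an open subset of $\mathbb C^n$, and let $H$ be a smooth complex hypersurface. The restriction of $(dd^cu)^n$ to $H$ is carried by a pluripolar subset of the manifold $H$.*
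2. *Let $H\subset X$ be a smooth hypersurface, and let $\mu$ be a measure on $H$ that vanishes on the pluripolar subsets of $H$. No $\varphi\in DMA(X,\omega)$ satisfies $\omega_\varphi^n=\mu$.*

Thus Phong's question has a negative answer. Also, area measure on a small disc in a complex line in $\mathbb C^2$ is a compactly supported measure outside the range of the Monge–Ampère operator.

### Method

The function $G$ is a limit of solutions whose measure consists of atoms and a uniform remainder on small balls around the poles. There are two main steps.

1. A compactly supported change of the potential pushes almost all of the remainder into the poles, along thin holomorphic curves (§§4–5). The local model is the perturbed power map of Li and Xia.
2. The resulting singularity is rigid: every normalized $\omega$-psh function with this singularity is $L^1$-close to the previous solution. We can therefore solve the equation again, with the remainder on smaller balls, at an arbitrarily small uniform cost away from the poles (§§3 and 6).

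Theorem B is proved independently in §7.

## 2. Preliminaries

Scale $\omega$ so that $\int_X\omega^n=1$. On $\mathbb C^n$, $|z|$ is the Euclidean norm, $\|z\|$ is the maximum norm, and $B(r)=\{|z|<r\}$. Put $\beta=dd^c|z|^2/2$, so that $\int_{B(r)}\beta^n=r^{2n}$. An $\omega$-psh function is *normalized* if its supremum is $0$.

For $u$ locally bounded off $S$, put
$$\operatorname{res}_p(u)=\omega_u^n(\{x_p\}),\qquad \nu_p(u)=\nu(u,x_p),\qquad e(u)=\int_{X\setminus S}\omega_u^n .$$

We use Bedford–Taylor theory and the following standard facts [D1, Ch. III; GZ].

- Mixed products of such functions are defined and multilinear, and their total masses are cohomological. Residual masses are superadditive and unchanged by bounded perturbations. The measure $\omega\wedge\omega_u^{n-1}$ does not charge $S$.
- If $u\le v$ are locally bounded, then $\omega_u^n\le\omega_v^n$ on $\{u=v\}$. The Monge–Ampère measure of the envelope of a continuous obstacle is carried by the contact set.
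- Normalized $\omega$-psh functions form a compact set in every $L^q$, $q<\infty$. Lelong numbers are upper semicontinuous on this set.

The next lemma is Richberg's gluing argument.

**Lemma 2.1 (patching).** *Let $O_0,\dots,O_k$ be an open cover of a manifold $M$, with $M\setminus O_0$ compact. Let $u_{\alpha,a}$ be functions on $O_\alpha$ whose differences tend to $0$ locally uniformly on overlaps as $a\to0$. Then there are fixed smooth functions $\chi_\alpha$, numbers $\epsilon_a\to0$, and functions $u_a$ on $M$ with these properties:*

- *$u_a$ is locally the maximum of some of the functions $u_{\alpha,a}+\epsilon_a\chi_\alpha$;*
- *an index $\alpha\ge1$ occurs only on a fixed compact subset of $O_\alpha$, and $u_a=u_{0,a}$ off these compact sets;*
- *$u_a=u_{\alpha,a}$ on a fixed neighbourhood of the points lying in $O_\alpha$ alone.*

*Proof.* Choose an open cover $(O''_\alpha)$ and open sets $O'_\alpha$ with $\overline{O''_\alpha}\subset O'_\alpha$ and $\overline{O'_\alpha}\subset O_\alpha$. Take $\overline{O'_\alpha}$ compact for $\alpha\ge1$. Let $-1\le\chi_\alpha\le0$ equal $0$ on $O''_\alpha$ and $-1$ near $\partial O'_\alpha$. Let $\epsilon_a\to0$ exceed all differences on the sets $\overline{O'_\alpha}\cap\overline{O'_{\alpha'}}$. Define $u_a(x)$ as the maximum of $u_{\alpha,a}+\epsilon_a\chi_\alpha$ over those $\alpha$ with $x\in O'_\alpha$. ∎

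We say that $u$ has *analytic poles* if it is finite and continuous off $S$, and $u=c\log|F|+O(1)$ near each $x_p$. Here $c\in\mathbb Q_{>0}$, and $F$ is a holomorphic map with an isolated zero at $x_p$. Such singularities are stable under sums. Taking generic linear combinations, we may assume that $F$ has $n$ components.

We call such a $u$ *ample* if there is a modification $\pi:Y\to X$, isomorphic over $X\setminus S$, with
$$\pi^*\omega_u=[D]+\theta_0+dd^ch .$$
Here $Y$ is smooth, $D$ is an effective $\mathbb Q$-divisor over $S$, $\theta_0$ is Kähler and $h$ is bounded. The $\omega$-psh functions $u'$ with $u'-u$ bounded then correspond to the bounded $\theta_0$-psh functions on $Y$. All of them satisfy $e(u')=\int_Y\theta_0^n>0$.

**Lemma 2.2 (adjusting poles).** *Let $u$ have analytic poles, with $\omega_u\ge\epsilon\omega$ for some $\epsilon>0$. Let $0<t<1$ and $0<\lambda_p^*<t\nu_p(u)$. There is an ample $u'$, equal to $u$ outside an arbitrarily small neighbourhood of $S$, with $\operatorname{res}_p(u')$ and $\nu_p(u')$ arbitrarily close to $t^n\operatorname{res}_p(u)$ and $\lambda_p^*$.*

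*Proof.* We may take $t$ rational. Let $\rho$ be a potential of $\omega$ near $x_p$. The function $v=u+(1-\epsilon)\rho$ is psh and equals $c\log\|F\|+O(1)$, where $F=(F_1,\dots,F_n)$ and $F_1$ has the least vanishing order. For large $C$, the function $\max(v,tc\log\|F\|-C)$ equals $v$ outside a small neighbourhood of $x_p$, and equals its second term near $x_p$.

As in [LX, Q], for integers $1\le k<d$ and $\sigma\ne0$ put
$$F^\sigma=(F_1^d,\ F_2^d+\sigma F_1^k,\ F_3^d,\dots,F_n^d).$$
The function $\frac1d\log\|F^\sigma\|$ has the same residual mass as $\log\|F\|$, and $k/d$ times its Lelong number. It converges to $\log\|F\|$ locally uniformly off $x_p$ as $\sigma\to0$. Lemma 2.1 lets us substitute it near $x_p$. For suitable $k/d$ this gives $u''$ with the required numbers and $\omega_{u''}\ge\epsilon\omega/2$.

Take a log resolution $\pi:Y\to X$ of the poles of $u''$ that is the blow-up of an ideal $\mathfrak b$ cosupported on $S$. Put $u'=u''+\kappa\chi\log|\mathfrak b|$, where $\chi$ is a cutoff near $S$ and $\kappa>0$ is small and rational. After removing its divisorial part, $\pi^*\omega_{u'}$ has bounded potentials and dominates a Kähler form. Its class is Kähler by Demailly's regularization [D2]. Residual masses and Lelong numbers depend continuously on $\kappa$. ∎

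## 3. Two estimates independent of the poles

The first is a Kołodziej-type stability estimate, proved by the envelope method of Guedj and Lu [GL].

**Lemma 3.1.** *Given $A\ge1$ and $\epsilon>0$, there is $\eta>0$, depending only on $X,\omega,A,\epsilon$, with the following property. Let $\psi$ and $v$ be normalized and ample, with $\psi-v$ bounded. If*
$$\omega_\psi^n\le A\,e(\psi)\,\omega^n\ \text{ on }X\setminus S,\qquad \|\psi-v\|_{L^1}\le\eta,$$
*then $\psi\ge v-\epsilon$.*

*Proof.* Let $V(t)$ be the $\omega^n$-volume of $\{\psi<v-t\}$. Suppose that $t>0$ and $0<V(t)<1/(2A)$. Define $b>1$ by $b^n=1/(2AV(t))$. Let $u$ be the largest $\omega$-psh function below
$$\min\big(\psi,\ b\psi-(b-1)(v-t)\big).$$
Since $u-\psi$ is bounded, $e(u)=e(\psi)$.

On $\{u=\psi\}\setminus S$ we have $\omega_u^n\le\omega_\psi^n$. The rest of the contact set lies in $\{\psi<v-t\}$. There the $\omega$-psh function $b^{-1}u+(1-b^{-1})(v-t)$ touches $\psi$ from below, so $\omega_u^n\le b^n\omega_\psi^n$. Integrating and dividing by $e(\psi)$ gives
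$$1\le A\operatorname{vol}\{u=\psi\}+Ab^nV(t).$$
Hence $\operatorname{vol}\{u=\psi\}\ge1/(2A)$. As $\|\psi\|_{L^1}$ is uniformly bounded, so is $\sup u$, and therefore so is $\|u\|_{L^{2n}}$.

On $\{\psi<v-t-s\}$ we have $u\le-bs$. By Chebyshev's inequality,
$$V(t+s)\le C\,V(t)^2s^{-2n},\qquad C=C(X,\omega,A).$$
The choice $s=(2CV(t))^{1/2n}$ at least halves $V$. By iteration, $V$ vanishes at $t+C'V(t)^{1/2n}$. Now take $t=\epsilon/2$ and use $V(t)\le2\eta/\epsilon$. ∎

The second estimate is the source of rigidity. Put $\chi(t)=e^t/(1+e^t)$.

**Lemma 3.2.** *Let $\varphi$ be $\omega$-psh and smooth off $S$, with $\theta=\omega_\varphi$ Kähler there. Let $u_l$ be $\omega$-psh with $u_l-\varphi\to0$ uniformly. Let $v_l$ be ample and equal to $u_l$ off a compact set $Z_l\supset S$, where*
$$\int_{Z_l}\omega\wedge\omega_{u_l}^{n-1}\to0 .$$
*Let $\psi_l$ be $\omega$-psh, with each $\psi_l-v_l$ bounded, and suppose $\psi_l\to\psi$ in $L^1$. Then $F=\chi(\psi-\varphi)$ lies in $W^{1,2}_{\rm loc}(X\setminus S)$, and*
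$$\int_{X\setminus S}dF\wedge d^cF\wedge\theta^{n-1}\le\limsup_l e(v_l).$$

*Proof.* All integrals are over $X\setminus S$. Put $h_l=\psi_l-v_l$ and $T_l=\omega_{v_l}^{n-1}$. Integration by parts on the modification attached to $v_l$ gives
$$\int d\chi(h_l)\wedge d^c\chi(h_l)\wedge T_l\le\int\chi'(h_l)\,dh_l\wedge d^ch_l\wedge T_l=\int\chi(h_l)(\omega_{v_l}-\omega_{\psi_l})\wedge T_l\le e(v_l).$$
For a real test 1-form $\xi$ on $X\setminus S$, define $\xi^c$ by the pointwise rule $(df)^c=d^cf$. By Cauchy–Schwarz,
$$\Big|\int\chi(h_l)\,d\xi^c\wedge T_l\Big|^2\le e(v_l)\int\xi\wedge\xi^c\wedge T_l .$$
By duality, it suffices to show that $T_l\to\theta^{n-1}$ and $\chi(h_l)T_l\to F\theta^{n-1}$ weakly on $X\setminus S$.

Put $T'_l=\omega_{u_l}^{n-1}$ and $F_l=\chi(\psi_l-\varphi)$. The currents $T_l$ and $T'_l$ agree off $Z_l$ and have the same total mass. Hence both $T_l-T'_l$ and $\chi(h_l)T_l-F_lT'_l$ tend to $0$ in mass. Also $T'_l\to\theta^{n-1}$, and $F_l\to F$ in $L^1$. It remains to show that $F_l(T'_l-\theta^{n-1})\to0$.

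With $\chi_1=\log(1+e^t)$, both $\chi_1$ and $\chi+\chi_1$ are convex, increasing, Lipschitz and bounded below. So, locally on $X\setminus S$, $F_l$ is a difference of uniformly bounded psh functions. Write $T'_l-\theta^{n-1}=dd^c(u_l-\varphi)\wedge R_l$, where $R_l=\sum_j\omega_{u_l}^j\wedge\theta^{n-2-j}$. For a test $(1,1)$-form $\Theta$,
$$\int F_l\Theta\wedge(T'_l-\theta^{n-1})=\int(u_l-\varphi)\,dd^c(F_l\Theta)\wedge R_l .$$
The measures $dd^c(F_l\Theta)\wedge R_l$ have bounded mass, by the Chern–Levine–Nirenberg and Cauchy–Schwarz inequalities. So the right side tends to $0$. ∎

## 4. Transporting mass along a curve

Write $z=(z_1,z')$ and $K=\{|z_1|=1,\ \|z'\|\le1\}$. Consider the following data.

- A bounded plane domain $\Sigma\ni0$, bounded by finitely many disjoint analytic Jordan curves $\gamma_i$.
- A negative harmonic function $g$ on $\Sigma\setminus\{0\}$, with $g=b\log|\tau|+O(1)$ at $0$ and $g=b_i\log|\xi_i|$ near $\gamma_i$. Here $b,b_i>0$, and $\xi_i$ is conformal near $\gamma_i$ and maps it bijectively onto the unit circle.
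- A holomorphic immersion $f$ of a neighbourhood of $\overline\Sigma$ into $\mathbb C^n$, with $f(0)=0$.
- Linear maps $E_i:\mathbb C^{n-1}\to\mathbb C^n$ such that the maps $\Phi_i(z)=f(\xi_i^{-1}(z_1))+E_iz'$ embed a neighbourhood $W$ of $K$ in $\mathbb C^n\setminus\{0\}$, with disjoint images.
- Functions $M_i=\max(0,a_{i1}\log|z_1|,\dots,a_{in}\log|z_n|)$, with $a_{il}>0$ and $\prod_la_{il}=b_i$.

The measure $(dd^cM_i)^n$ has mass $b_i$ and lives on the unit torus. The next proposition moves all these masses to the origin.

**Proposition 4.1.** *Let $\Omega$ be a neighbourhood of $f(\overline\Sigma)\cup\bigcup\Phi_i(K)$, and let $\epsilon>0$. For all small $a>0$ there is a function $w$ with compact support in $\Omega$, finite and continuous off $0$, such that:*

1. *$dd^c(w+M_i\circ\Phi_i^{-1})\ge-\epsilon\beta$ on $\Phi_i(W)$;*
2. *$dd^cw\ge-\epsilon\beta$ outside a compact subset of $\bigcup\Phi_i(W)$;*
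3. *$w=\max(a\log\|y\|,\ a^{1-n}b\log|\tau|)+O(1)$ in suitable coordinates $(\tau,y)\in\mathbb C\times\mathbb C^{n-1}$ at $0$. In particular, $w$ has residual mass $b$.*

*Proof.* **Step 1: separating the sheets.** Near $\overline\Sigma$, choose a smooth field of complex hyperplanes $\mathcal H_\tau$ complementary to $f'(\tau)$ and equal to $\operatorname{im}E_i$ near $\gamma_i$. This is possible because the complements of a line form an affine space.

In the total space of $\mathcal H$, let $\mathcal K$ be the union of the zero section over $\overline\Sigma$ and the sets
$$K_i=\{(\xi_i^{-1}(z_1),E_iz'):z\in K\}.$$
The map $\Phi(\tau,h)=f(\tau)+h$ is a local diffeomorphism from a neighbourhood $\mathcal N$ of $\mathcal K$ into $\Omega$. Give $\mathcal N$ the pulled-back complex structure. Near $K_i$, $z$ is a holomorphic chart in which $\Phi=\Phi_i$. We build a function on $\mathcal N$ and push it forward.

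**Step 2: winding the curve.** For $l<n$ put $d_{il}=\lfloor a_{il}/a\rfloor$. For $l\ge2$ put $D_{il}=d_{i1}\cdots d_{i,l-1}$. Let $\rho_i$ be a cutoff equal to $1$ near $\gamma_i$, supported in a small collar. On a slight enlargement of $\Sigma$, set
$$h_a=\sum_i\rho_i\,E_i(\xi_i^{D_{i2}},\dots,\xi_i^{D_{in}}).$$
The form $\bar\partial h_a$ is supported in a fixed compact subset of $\Sigma$, where $|\xi_i|<1$. So it tends to $0$ uniformly as $a\to0$. The Cauchy transform gives $r_a\to0$ uniformly, with $r_a(0)=0$, such that $f_a=f+h_a+r_a$ is holomorphic. Then $f_a(0)=0$, and $f_a\to f$ locally uniformly in $\Sigma$. The function $r_a$ is holomorphic near each $\gamma_i$.

**Step 3: local functions.** On $O_0=\mathcal N\setminus\mathcal K$, take the function $0$.

Let $O_i\Subset W$ be a small neighbourhood of $K_i$, lying over $\{\rho_i=1\}$. Define coordinates $\zeta$ on $O_i$ by
$$\Phi=(f+r_a)(\xi_i^{-1}(\zeta_1))+E_i\zeta'.$$
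They converge to $z$ as $a\to0$. Dropping the index $i$ from the weights and exponents, put
$$y_l=\zeta_l-\zeta_{l-1}^{d_{l-1}}\quad(2\le l\le n),\qquad L_a=\max\big(a\log\|y\|,\ a'_n\log|\zeta_n|\big),$$
where $a'_n=a^{1-n}b_i/D_n\to a_n$. The function $L_a$ is continuous and psh on $O_i$, and $\{y=0\}$ is the curve $f_a$. On $O_i$, take the function $L_a-M_i$.

Cover the rest of $\mathcal K$ by finitely many small neighbourhoods of points $(\tau_0,0)$ with $\tau_0\in\Sigma$. Choose them disjoint from the $K_i$, with only one containing $(0,0)$. On each, fix a linear map $E$ with image complementary to $f'(\tau_0)$, and define coordinates $(\tau,y)$ by $\Phi=f_a(\tau)+Ey$. Take the psh function
$$\max\big(a\log\|y\|,\ a^{1-n}g(\tau)\big).\tag{4.1}$$

**Step 4: the differences tend to zero on overlaps.** First consider points outside $\mathcal K$. Near such a point, (4.1) tends to $0$ uniformly. We claim the same for $L_a-M_i$.

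Each term of $L_a$ is at most $M_i+o(1)$. On $\{|z_l|>1\}$, one term converges locally uniformly to $a_l\log|z_l|$: this is $a\log|y_{l+1}|$ if $l<n$, and the last term if $l=n$. Hence $\max(L_a,0)\to M_i$ locally uniformly. It remains to see that $L_a\ge-o(1)$ near the given point.

This is clear if $\|z\|>1$. Otherwise $|z_1|<1$ and $z'\ne0$. Let $l\ge2$ be the first index with $z_l\neq0$. Then $|z_{l-1}|<1$, so $|y_l|$ is bounded below near the point. This proves the claim.

Now consider a point of $\mathcal K$ in an overlap. It lies on the zero section over $\Sigma\setminus\{0\}$. Suppose that $(\tau,y)$ and $(\tilde\tau,\tilde y)$ are two coordinate systems near it, both converging to coordinate systems as $a\to0$, and that in both the point $(\tau,0)$ is $f_a(\tau)$. Then, uniformly in $a$,
$$\|y\|\asymp\|\tilde y\|,\qquad|\tau-\tilde\tau|\le C\|y\|.$$
Where $\|y\|\ge a^n$, both versions of (4.1) are $O(a\log(1/a))$, since $g<0$. Where $\|y\|\le a^n$, their corresponding terms differ by $O(a)$. So the two versions differ by $o(1)$.

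If the point lies in $O_i$, then $(\xi_i^{-1}(\zeta_1),y)$ is such a coordinate system near it. In this system, (4.1) is $L_a$ with $\zeta_n$ replaced by $\zeta_1^{D_n}$. Power maps are 1-Lipschitz on the disc of radius $1/2$, so $|\zeta_n-\zeta_1^{D_n}|\le n\|y\|$ near the point. Where $\|y\|\le a^n$, the replacement therefore changes $\max(\|y\|^{a/a'_n},|\zeta_n|)$ by a factor $1+o(1)$. Where $\|y\|\ge a^n$, both functions are again $o(1)$. Since $M_i=0$ near the point, Step 4 is complete.

**Step 5: conclusion.** Lemma 2.1 gives a function $\tilde w$ on $\mathcal N$, with support in a fixed compact set. It satisfies $dd^c(\tilde w+M_i)\ge-o(1)\Phi^*\beta$ on $O_i$, and $dd^c\tilde w\ge-o(1)\Phi^*\beta$ off a compact subset of $\bigcup_i O_i$. Put
$$w(x)=\sum_{\Phi(\tilde x)=x}\tilde w(\tilde x).$$
The number of nonzero terms is bounded independently of $a$, and at most one preimage lies in one of the neighbourhoods $O_i$ of the $K_i$. This gives (1) and (2). The only pole of $\tilde w$ is at $(0,0)$, where $\tilde w$ equals (4.1). This gives (3). ∎

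## 5. Absorbing the mass of a ball

The next proposition assumes no symmetry of the metric, only a lower bound on its volume form.

**Proposition 5.1.** *Let $\theta=dd^cu$, where $u$ is psh on $B(3)$ and smooth off $0$. Suppose that $\theta\ge c_0\beta$, and that $\theta^n\ge\Lambda\beta^n$ on $B(1)\setminus\{0\}$, with $c_0,\Lambda>0$. For every $\epsilon>0$ there are functions $w^0,w^1$, with compact support in $B(3)$, such that:*

1. *$w^0$ is continuous and vanishes near $0$, $|w^0|\le\epsilon$, and $\theta+dd^cw^0\ge0$;*
2. *$w^1$ is finite and continuous off $0$, and has an analytic pole at $0$ of residual mass at least $\Lambda-\epsilon$;*
3. *$\theta+dd^c(w^0+w^1)\ge c\beta$ for some $c>0$;*
4. *$\int_{\operatorname{supp}w^1}\beta\wedge(\theta+dd^cw^0)^{n-1}\le\epsilon$.*

*Proof.* **Step 1: packing by ellipsoids centred on lines.** We claim that there is $C$ such that, for all small $\delta>0$, the following objects exist.

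- **(P1)** A finite set $\mathcal V$ of unit vectors, spanning complex lines at mutual angles at least $\delta/C$. For each $v\in\mathcal V$, finitely many $\delta/C$-separated points $c_i\in\mathbb C$ with $1/C\le|c_i|\le1$.
- **(P2)** Numbers $t_i\in[\delta^2/C,C\delta^2]$ and affine maps $A_i(z)=c_iv+L_iz$, with $\|L_i\|\le C\delta$ and $\|L_i^{-1}\|\le C/\delta$. The ellipsoids $A_i(B(1))$, taken over all $v$ and $i$, are disjoint and lie in $B(1)\setminus\{0\}$. Moreover,
$$A_i^*\theta\ge t_i\beta,\qquad\sum_{v,i}t_i^n\ge\Lambda-\epsilon/2.$$
- **(P3)** Rotation-invariant measures $\sigma_v$ on the unit disc, with densities at most $C$. The measure with mass $\delta^{2-2n}t_i^n$ at each $c_i$, minus $\sigma_v$, tends weakly to $0$ as $\delta\to0$, uniformly in $v$.

Fix a small $\epsilon'>0$, and first consider a compact family of constant Hermitian metrics $H$. By Vitali's theorem, finitely many disjoint closed $H$-balls fill more than a fraction $1-\epsilon'$ of an open cube. This persists when the centres and $H$ are perturbed. Hence one integer $k$ has the following property for the whole family. The cube $(0,k)^{2n}$ contains disjoint $H$-balls with integer centres, radii bounded below, and total volume exactly $(1-\epsilon')k^{2n}$.

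Extend this packing periodically in the last $n-1$ complex variables. Divide a square of side $k^n$ in the first variable into $k^{2n-2}$ squares of side $k$. Index them by $\gamma\in(\mathbb Z/k)^{2n-2}$. Over the square $\gamma$, place a copy of the packing translated by $\gamma$ in the last variables. Then, for *every* $y\in\mathbb Z^{2n-2}$, the balls centred on $\mathbb C\times\{y\}$ have total volume $1-\epsilon'$ times the area of the large square.

Now use coordinates $z=(\tau,\tau y)$. In them, the density of $\beta^n$ is a constant times $|\tau|^{2n-2}$. Fill all but $\epsilon'$ of the volume of $B(1)$ by finitely many compact products $\mathcal A\times Q$, where $\mathcal A$ is a round annulus centred at $0$ and the cubes $Q$ are disjoint.

After subdividing the cubes and shrinking them slightly, we can choose on each product a continuous family of constant positive forms $H_\tau$ with
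$$H_\tau\le(1-\epsilon')\theta(\tau,y),\qquad H_\tau^n=(1-2\epsilon')^n\Lambda\beta^n(\tau,y)\qquad(y\in Q).$$
A suitable multiple of $\theta(\tau,y_Q)$, with $y_Q\in Q$ fixed, will do.

Over each grid square of side $k^n\delta$ in $\mathcal A$, use the above packing scaled by $\delta$, for the form $H_\tau$ at the centre of the square. Keep the balls centred on those lines $y\in\delta\mathbb Z^{2n-2}\cap Q$ whose distance from $\partial Q$ exceeds $2nk\delta$. Each ball is the image of $B(1)$ under an affine map pulling $H_\tau$ back to some $t\beta$, and $t^n$ is its $H_\tau^n$-volume.

Finally, shrink each ball by the factor $1-\epsilon'$, and replace $(\tau,y)\mapsto z$ by its linearization at the centre. The error is $O(\delta^2)$, so the images remain disjoint. For small $\epsilon'$ this gives (P1) and (P2). Property (P3) is convergence of Riemann sums, because the density of $H_\tau^n$ depends only on $|\tau|$.

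We now fix $s\in(0,1)$ with $s^n(\Lambda-\epsilon/2)\ge\Lambda-\epsilon$. Small parameters $\eta,\kappa,\delta$ will be chosen in this order. Below, $o(1)$ refers to $\delta\to0$ and is uniform in $v$ and $i$.

**Step 2: a curve for each line.** Fix $v\in\mathcal V$, and number its points $c_i$ by $i\ge1$. Put $b_i=(st_i)^n$ and $b_0=q^n\delta^{2n-2}$. Choose $q\in[\kappa,2\kappa]$ so that $b=b_0+\sum_{i\geq1} b_i$ is rational. Let
$$g_c(\tau)=\log\Big|\frac{2(\tau-c)}{4-\bar c\tau}\Big|,\qquad g=b_0g_0+\sum_{i\ge1}b_i(g_0-g_{c_i}).$$
Write $\hat g=\delta^{2-2n}g$ and, for $i\ge1$, $\hat b_i=\delta^{2-2n}b_i\asymp\delta^2$. Let $\Delta_i$ be the disc of radius $\delta/(2C)$ about $c_i$.

On $\{|\tau|\le3\}$,
$$\sum_{i\geq1:\ \tau\notin\Delta_i}\hat b_i\,g_{c_i}(\tau)=s^n\int g_c(\tau)\,d\sigma_v(c)+o(1).$$
This follows from (P3), because the terms with $|c_i-\tau|<\rho$ contribute $O(\rho^2\log(1/\rho))$ for small fixed $\rho$. The mean of $g_c(\tau)$ over $|c|=\rho$ is $\log\max(|\tau|,\rho)-\log2$. This is at least $g_0(\tau)$, with equality for $|\tau|\ge\rho$. We obtain three facts.

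- On $\{3/2\le|\tau|\le3\}$, we have $\hat g=q^n\log|\tau/2|+o(1)$. So $g=b_0\log|\xi_0|$ there, with $\xi_0$ holomorphic and $\xi_0\to\tau/2$ in the interior.
- We have $g<0$ on $\{|\tau|<2\}\setminus\bigcup\Delta_i$. For $|\tau|\le3/2$ this follows from the estimate. On the remaining annulus it follows from the maximum principle, since $g=0$ on $|\tau|=2$.
- On $\Delta_i$, we have $\hat g=\operatorname{Re}h_i-\hat b_i\log|\tau-c_i|$, with $h_i$ holomorphic and $-C'\le\operatorname{Re}h_i\le-c'<0$. The constants are independent of $\delta$.

Put $\xi_i=e^{h_i/\hat b_i}/(\tau-c_i)$ and $\alpha_i=e^{h_i(c_i)/\hat b_i}$. Then $g=b_i\log|\xi_i|$ on $\Delta_i$, and $|\alpha_i|\le e^{-c''/\delta^2}$ with $c''>0$. Since $h_i'=O(1/\delta)$ on the concentric half disc,
$$\xi_i=(1+O(\delta))\frac{\alpha_i}{\tau-c_i}\qquad\text{for }|\tau-c_i|\le\delta^4.$$
On the rest of $\Delta_i$ we have $g<0$. Thus $\Sigma=\{|\tau|<2,\ g<0\}$ is a disc with one exponentially small hole around each $c_i$, and $g$ and the $\xi_i$ are as in §4.

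Let $e_1=(1,0,\dots,0)$, and define
$$f(\tau)=\tau v+\eta\sum_{i\ge1}\alpha_i\Big(\frac1{\tau-c_i}+\frac1{c_i}\Big)L_ie_1+\tau v'.$$
Here $v'$ is a generic vector with $|v'|\le\delta^2$. Since $n\ge2$, genericity makes $f$ an immersion. We have $f(0)=0$, and $f(\overline\Sigma)\subset B(3)$ by the maximum principle.

For $i\ge1$ put $E_iz'=\eta L_i(0,z')$. Then
$$A_i^{-1}\Phi_i(z)=\eta z+o(1)\qquad\text{on }\{1/2<|z_1|<2,\ \|z'\|<2\}.\tag{5.1}$$

**Step 3: defining $w^0$.** We arrange that, for all $v$ and all $i\ge0$,
$$dd^cw^0\ge-s^{1/4}\theta,\qquad w^0\circ\Phi_i-M_i\ \text{ is constant near }K.\tag{5.2}$$

*The ellipsoids.* Put $R=s^{1/6}$. Let $U'=R^2\big(R^2\log(|z|/R)+(R^2-|z|^2)/2\big)$ on $B(R)$, and $U'=0$ elsewhere. On $B(1)$ put
$$U=\max\big(U',\ s\log\max(\|z\|,\eta)-1\big).$$
This function is continuous, has compact support, and satisfies $dd^cU\ge-s^{1/3}\beta$. Since $R^4>s$, it equals its second term on $\{\|z\|<4\eta\}$ when $\eta$ is small.

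Let $M_i=st_i\max(0,\log\|z\|)$, whose weights have product $b_i$. By (5.1) and Lemma 2.1, we can change $U$ by $o(1)$ near $\eta K$, obtaining $U_i$ with $dd^cU_i\ge-s^{1/4}\beta$ and with $t_iU_i\circ A_i^{-1}\circ\Phi_i-M_i$ constant near $K$. Put $w^0=t_iU_i\circ A_i^{-1}$ on $A_i(B(1))$.

*The outer circles.* Let $J:\mathbb C^{n-1}\to v^\perp$ be an isometry, and put
$$\Psi(z)=f(\xi_0^{-1}(z_1))+c_*\delta Jz'\qquad(0.9<|z_1|<1.1,\ \|z'\|<1).$$
For a small constant $c_*$ depending only on $C$ and $n$, these maps are embeddings into $B(3)\setminus\overline{B(1)}$. Their images for different $v$ are disjoint. Also $\Psi^*\beta\asymp dd^c(|z_1|^2+\delta^2|z'|^2)$.

Fix nonpositive quasi-psh functions $\ell_1(z_1)$ and $\ell_2(z')$, compactly supported in this annulus and polydisc, and continuous except for the pole of $\ell_2$. Require that $\ell_1=-1+\max(0,\log|z_1|)$ near the unit circle, and $\ell_2=\log\|z'\|$ near $0$. Put
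$$w^0\circ\Psi=q\max\big(\ell_1(z_1),\ \delta^2\ell_2(z')\big).$$
This is continuous with compact support. It satisfies $|w^0|\le C_1\kappa$ and $dd^cw^0\ge-C_1\kappa\beta$, with $C_1$ independent of $\kappa$ and $\delta$.

Take $E_0=c_*\delta e^{-1/\delta^2}J$, and let $M_0$ have weights $(q,q\delta^2,\dots,q\delta^2)$. Their product is $b_0$, and $w^0\circ\Phi_0=M_0-q$ near $K$.

Set $w^0=0$ elsewhere. For small $\kappa$ and $\delta$, (5.2) and (1) hold.

**Step 4: defining $w^1$.** Let $T=(\theta+dd^cw^0)^{n-1}$. Let $Z$ be the union, over all lines, of the sets $f(\overline\Sigma)$ and $\Phi_i(K)$. We claim that $\int_Z\beta\wedge T<\epsilon$.

- The curves have measure zero, because the potential is locally bounded off $0$.
- For $i\ge1$, we have $\Phi_i(K)\subset A_i(B(2\sqrt n\,\eta))$. Apply Lelong's monotonicity formula to the currents $A_i^*T$, which have bidimension $(1,1)$. It bounds the total mass of these sets by $C_2\eta^2\int_{B(1)}\beta\wedge T$, with $C_2=C_2(C,n)$. By Stokes, the last integral equals $\int_{B(1)}\beta\wedge\theta^{n-1}$.
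- The sets $\Phi_0(K)$ lie in the shell $\{\,||z|-2|\le\eta\}$. Its $\beta\wedge\theta^{n-1}$-mass is small for small $\eta$. Its $\beta\wedge T$-mass is then small for small $\kappa$ and $\delta$, because $w^0\to0$ uniformly.

This proves the claim. Choose a neighbourhood $\Omega\Subset B(3)$ of $Z$ with mass less than $\epsilon$.

Apply Proposition 4.1 to each of the finitely many curves, with $a$ rational and with $W$ so small that the second part of (5.2) holds on $W$. Let $w^1$ be the sum of the resulting functions. If the errors in Proposition 4.1 are small enough, (5.2) gives (3). Property (4) holds by the choice of $\Omega$. The pole is analytic because $a$ and the numbers $b$ are rational. Its mass is at least
$$\sum_v b\ \ge\ s^n\sum_{v,i}t_i^n\ \ge\ \Lambda-\epsilon.\qquad∎$$

## 6. Proof of Theorem A

Sufficiently small $\lambda'_p>0$ always satisfy the hypotheses, so it is enough to prove the statement with prescribed Lelong numbers.

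Fix coordinates at each $x_p$, with balls $B_p(r)$, and put $\mathcal B(r)=\bigcup_pB_p(r)$. All radii are small enough that the balls $B_p(4r)$ are defined and disjoint.

A *stage of radius $r$* is a normalized ample function $\varphi$ such that
$$\operatorname{res}_p(\varphi)<m_p,\qquad\nu_p(\varphi)>\lambda_p\qquad\text{for all }p,\tag{6.1}$$
and
$$\omega_\varphi^n=\sum_p\big(m_p-\operatorname{res}_p(\varphi)\big)\,r^{-2n}\mathbf 1_{B_p(r)}\,\beta^n\qquad\text{on }X\setminus S.$$

Every ample $v$ satisfying (6.1) determines a stage $v[r]$ with $v[r]-v$ bounded. Indeed, the prescribed measure has mass $e(v)$ and bounded density on the modification $Y$, so Kołodziej's theorem [K1] gives a continuous solution there. In particular, stages exist: use the Kähler class in Theorem A, after making the $\lambda'_p$ rational.

**Proposition 6.1.** *Let $\varphi$ be a stage of radius $r$, let $0<r'<r$, and let $\epsilon>0$. There is a stage $\varphi'$ of radius $r'$ with*
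$$\|\varphi'-\varphi\|_{L^1}\le\epsilon,\qquad|\varphi'-\varphi|\le\epsilon\ \text{ off }\mathcal B(3r),\qquad\nu_p(\varphi')<\lambda_p+\epsilon .$$

*Proof.* **Step 1: smoothing.** On the modification attached to $\varphi$, the density $\varrho$ of $\omega_\varphi^n|_{X\setminus S}$ is bounded and piecewise continuous. Choose uniformly bounded, smooth, positive densities $\varrho_k\ge(1-1/k)\varrho$ with the same integral. They converge to $\varrho$ in $L^1$.

Yau's theorem [Y] and Kołodziej's stability theorem [K2] give ample functions $\varphi_k$, smooth off $S$, with $\varphi_k-\varphi\to0$ uniformly. On $X\setminus S$, the forms $\theta_k=\omega_{\varphi_k}$ satisfy
$$\theta_k\ge c_k\omega\quad(c_k>0),\qquad\theta_k^n\ge(1-1/k)\,\omega_\varphi^n .$$

**Step 2: absorption.** For $l\ge k$, apply Proposition 5.1 to $\theta_k$ in each rescaled ball $B_p(3r)$, with error $1/l$. Let $w^0,w^1$ be the sums over $p$ of the resulting functions, and put $u_{kl}=\varphi_k+w^0$.

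The function $u_{kl}+w^1$ is strictly $\omega$-psh and has analytic poles. Its Lelong numbers are at least those of $\varphi$. Its residual masses are at least $m_p-2/k$. They sum to at most $1$, so they are also at most $m_p+2N/k$.

Apply Lemma 2.2 with $t=1-C/k$, where $C$ is a large fixed constant. For large $k$ we obtain ample functions $v_{kl}$ satisfying (6.1), with
$$e(v_{kl})\le C'/k,\qquad\nu_p(v_{kl})<\lambda_p+\epsilon .$$
Moreover, $v_{kl}=u_{kl}$ off a compact subset of $\mathcal B(3r)$ whose $\omega\wedge\omega_{u_{kl}}^{n-1}$-mass tends to $0$ as $l\to\infty$.

**Step 3: rigidity.** *For every $\eta>0$ there are pairs $(k,l)$, with $k$ arbitrarily large, such that every normalized $\omega$-psh function $\psi$ with $\psi-v_{kl}$ bounded satisfies $\|\psi-\varphi\|_{L^1}<\eta$.*

Otherwise, choose a counterexample $\psi_{kl}$ for all large $k$ and all $l\ge k$. Let $\psi_k$ be an $L^1$ cluster point as $l\to\infty$, and let $\psi$ be a cluster point of the $\psi_k$. Then $\psi$ is normalized and $\|\psi-\varphi\|_{L^1}\ge\eta$.

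By Lemma 3.2, $F_k=\chi(\psi_k-\varphi_k)$ satisfies $\int|dF_k|^2_{\theta_k}\theta_k^n=O(1/k)$. On $\mathcal B(r)\setminus S$ we have $\theta_k^n\ge c\,\omega^n$, with $c>0$ independent of $k$. Since $|dF_k|_\omega^2\le|dF_k|^2_{\theta_k}\operatorname{tr}_\omega\theta_k$,
$$\Big(\int_{\mathcal B(r)\setminus S}|dF_k|_\omega\,\omega^n\Big)^2\le\frac nc\int_{X\setminus S}|dF_k|^2_{\theta_k}\theta_k^n\ \int_X\theta_k\wedge\omega^{n-1}\longrightarrow0 .$$
Hence $\psi-\varphi$ is constant on each punctured ball $B_p(r)\setminus\{x_p\}$.

For large $C$, the function $\max(\psi,\varphi-C)$ differs from $\varphi$ by a bounded function, and has the same Monge–Ampère measure on $\mathcal B(r)$. That set carries the entire mass, so the two measures agree everywhere. Bounded solutions on a compact Kähler manifold are unique up to constants [B1]. Applied on $Y$, this shows that $\max(\psi,\varphi-C)-\varphi$ is constant. Letting $C\to\infty$ and using the normalization gives $\psi=\varphi$, a contradiction.

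**Step 4: solving again.** Take $\eta$ small and $(k,l)$ as in Step 3, with $k$ large. Put $v=v_{kl}-\sup v_{kl}$ and $\varphi'=v[r']$. Both functions are within $\eta$ of $\varphi$ in $L^1$.

Off $S$ we have $\omega_{\varphi'}^n\le A\,e(\varphi')\,\omega^n$, where $A$ depends on $r'$ but not on $k$ or $l$. For small $\eta$, Lemma 3.1 gives $\varphi'\ge v-\epsilon/2$.

Off $\mathcal B(3r)$, the difference $v-\varphi_k$ is constant. This constant is small, since $v$ and $\varphi_k$ are both $L^1$-close to $\varphi$. Hence $\varphi'\ge\varphi-\epsilon$ there. The bound $\varphi'\le\varphi+\epsilon$ on the same set follows for small $\eta$ from Hartogs' lemma, because $\varphi$ is continuous off $S$. ∎

**End of the proof.** Choose radii $r_j\downarrow0$. Apply Proposition 6.1 repeatedly to obtain stages $\varphi_j$ of radius $r_j$, with error $\epsilon_j\le2^{-j}$ in passing from $\varphi_j$ to $\varphi_{j+1}$.

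By upper semicontinuity, each $\varphi_j$ is the centre of an $L^1$-ball of $\omega$-psh functions on which $\nu_p<\nu_p(\varphi_j)+1/j$ for all $p$. Choose the errors successively so that $\sum_{i\ge j}\epsilon_i$ is less than the radius of this ball.

The sequence converges in $L^1$, and locally uniformly on $X\setminus S$, to an $\omega$-psh function $G$. Thus $G$ is finite and continuous off $S$, and $\omega_G^n=0$ there.

Let $\rho$ be a cutoff equal to $1$ near $x_p$ and $0$ near the other poles. Integration by parts expresses $\int\rho\,\omega_{\varphi_j}^n$ in terms of $\varphi_j$ near the support of $d\rho$, where the convergence is uniform. Hence
$$\operatorname{res}_p(G)=\lim_j\int\rho\,\omega_{\varphi_j}^n=m_p .$$
An atom forces $G(x_p)=-\infty$ [C2, Theorem 5.11].

Finally, upper semicontinuity gives $\nu_p(G)\ge\lim\nu_p(\varphi_j)=\lambda_p$. The choice of errors gives $\nu_p(G)<\nu_p(\varphi_j)+1/j$ for every $j$. So $\nu_p(G)=\lambda_p$. ∎

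For the Corollary, note that $\pi^*\{\omega\}-\lambda'\{E\}$ is Kähler for $0<\lambda'<\varepsilon$. Its volume $1-(\lambda')^n$ is then positive, so Theorem A applies. The upper bound by $\varepsilon$ is in [CG, Q].

## 7. Proof of Theorem B

We use Cegrell's classes $\mathcal E_0\subset\mathcal F$ on balls and polydiscs, with the following known facts.

- A function in the domain of definition agrees locally, up to a constant, with a function in $\mathcal F$ [B2, C2].
- Integration by parts holds in $\mathcal F$. For $h\le0$ psh, the integral $\int-h\,dd^cu_1\wedge\dots\wedge dd^cu_n$ increases when the $u_j\in\mathcal F$ decrease. Also
$$\int dd^cu_1\wedge\dots\wedge dd^cu_n\le\prod_j\Big(\int(dd^cu_j)^n\Big)^{1/n}.$$
A function in $\mathcal F$ with zero mass is zero [C2].
- In dimension $k$, put $\mathcal I(h)=\int-h\,(dd^ch)^k$. For $h,v\in\mathcal E_0$, we have $\int-h\,(dd^cv)^k\le\mathcal I(h)^{1/(k+1)}\mathcal I(v)^{k/(k+1)}$ [C1].
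- In dimension $k$, every measure is the sum of a measure carried by a pluripolar set and a measure $f(dd^cv)^k$, with $v\in\mathcal E_0$ and $f\ge0$ [C2, Theorem 5.11].
- A measure dominated by $(dd^cu)^n$, with $u\in\mathcal F$, is the Monge–Ampère measure of a function in $\mathcal F$ [ÅCCP, Theorem 4.14].

### The local statement

Work in $\mathbb D^{n-1}\times\mathbb D$, with coordinates $(z,w)$ and $H=\{w=0\}$. Put $P=\{\|z\|<1/3,\ |w|<1/2\}$.

If (1) fails, the facts above give, in suitable such coordinates, functions $u\in\mathcal F(\mathbb D^n)$ and $v\in\mathcal E_0(\mathbb D^{n-1})$ with the following property. The measure $\mu=(dd^cu)^n$ is nonzero, is carried by $H\cap P$, and satisfies $\mu\le(dd^cv)^{n-1}$ on $H$. Let $m$ be its mass.

Put $u_t=\max(u,-t)$ and $\mu_t=(dd^cu_t)^n$, so that $\mu_t\to\mu$. The measure $\mathbf 1_{\{u>-t\}}\mu_t$ is dominated by $\mu$ and does not charge $H$. So $\mu_t$ is carried by $\{u\le-t\}$.

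For $L>0$ put $\phi_L=\max(L\log\|z\|,\log|w|)\in\mathcal F$. We bound the mass of $\mu_t$ far from $H$ and near $H$ separately.

**Step 1: far from $H$.** Let $E\subset P\cap\{u\le-t,\ |w|\ge e^{-L}\}$ be compact. Let $h\in\mathcal E_0$ be its regularized relative extremal function. Since $h\ge u/t$, the measure $(dd^ch)^n$ has mass at most $mt^{-n}$. It is supported on $E$. So, for every $L'$,
$$\int-h\,dd^c\phi_{L'}\wedge(dd^ch)^{n-1}=\int-\phi_{L'}\,(dd^ch)^n\le Lmt^{-n}.$$
As $L'\to\infty$, $\phi_{L'}$ decreases to $\log|w|$. Since $-h$ is lower semicontinuous, we get $\mathcal I(h|_H)\le Lmt^{-n}$.

Now $h|_H\in\mathcal E_0(\mathbb D^{n-1})$, and $h=-1$ on $E$ off a pluripolar set. Therefore
$$\mu_t(E)\le\int-h\,d\mu_t\le\int-h\,d\mu\le\int_H-h\,(dd^cv)^{n-1}\le C(L/t^n)^{1/n}.$$
Taking the supremum over $E$ gives
$$\mu_t\big(P\cap\{|w|\ge e^{-L}\}\big)\le C(L/t^n)^{1/n}.\tag{7.1}$$

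**Step 2: near $H$.** Put $\hat\phi_L=L^{1/n-1}\phi_L$ and $J(L)=\int dd^c\hat\phi_L\wedge(dd^cu)^{n-1}$. On $P\cap\{|w|<e^{-L}\}$ we have $\phi_L\le-L$. Integration by parts and monotonicity give
$$\mu_t\big(P\cap\{|w|<e^{-L}\}\big)\le\frac1L\int-u_t\,dd^c\phi_L\wedge(dd^cu_t)^{n-1}\le(t^n/L)^{1/n}J(L).\tag{7.2}$$

**Step 3: $\liminf_{L\to\infty}J(L)=0$.** A positive combination of the $\phi_L$ is a homogeneous convex function of the logarithms of the moduli of the coordinates. It is locally bounded off $0$. Hence its Monge–Ampère measure, and every mixed product of the $\phi_L$, is supported at $0$.

Let $L_1\le\dots\le L_n$. We have $\phi_{L_j}\ge L_j\log|z_j|$ for $j<n$, and $\phi_{L_n}\ge\log|w|$. Demailly's comparison theorem [D1, III.7] gives
$$\int dd^c\hat\phi_{L_1}\wedge\dots\wedge dd^c\hat\phi_{L_n}\le L_1\cdots L_{n-1}\prod_jL_j^{1/n-1}=\prod_j(L_j/L_n)^{1/n}.$$

Fix an integer $k\ge2$ and $R\ge k^{n^2}$, and put $\phi=\sum_{j=1}^k\hat\phi_{R^j}$. In the expansion of $\int(dd^c\phi)^n$, each of the $k$ diagonal terms is at most $1$. Every other term is at most $R^{-1/n}\le k^{-n}$. So $\int(dd^c\phi)^n\le k+1$, and
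$$\sum_{j=1}^kJ(R^j)=\int dd^c\phi\wedge(dd^cu)^{n-1}\le(k+1)^{1/n}m^{1-1/n}.$$
Since $n\ge2$, the right side is $o(k)$. This proves the claim.

Choose $L\to\infty$ with $J(L)\to0$, and put $t^n=L/\epsilon$. By (7.1) and (7.2),
$$m=\mu(P)\le\liminf\mu_t(P)\le C\epsilon^{1/n}.$$
As $\epsilon>0$ is arbitrary, $m=0$, a contradiction. ∎

### The global statement

Suppose that $\varphi\in DMA(X,\omega)$ has measure $\mu$ as in (2). Choose a coordinate ball $U=\{|z|<1\}$ with $\mu(U)>0$.

Let $\varphi_j\downarrow\varphi$ be smooth and $\omega$-psh [D2]. Let $\tilde\varphi_j\ge\varphi_j$ be the continuous $\omega$-psh function that equals $\varphi_j$ off $U$ and has zero Monge–Ampère measure in $U$. These functions decrease to some $\tilde\varphi\ge\varphi$.

For $k\ge j$, let $u_{jk}$ be the largest psh function on $U$ below $\min(0,\varphi_j-\tilde\varphi_k)$. The comparison principle gives $\varphi_j-\tilde\varphi_j\ge A_j(|z|^2-1)$ for some $A_j>0$. Hence $u_{jk}\ge A_j(|z|^2-1)$.

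Either $u_{jk}=0$, or $u_{jk}<0$ and its measure is carried by the set where $u_{jk}+\tilde\varphi_k$ touches $\varphi_j$ from below. In both cases
$$(dd^cu_{jk})^n\le\omega_{\varphi_j}^n .$$

The functions $u_{jk}$ increase in $k$ and decrease in $j$. So $u_j=(\lim_ku_{jk})^*$ is a decreasing sequence in $\mathcal E_0(U)$, with
$$(dd^cu_j)^n\le\omega_{\varphi_j}^n,\qquad u_j+\tilde\varphi\le\varphi_j .$$
Its limit $u$ lies in $\mathcal F(U)$ and satisfies $(dd^cu)^n\le\mu$ and $u+\tilde\varphi\le\varphi$.

By (1), $(dd^cu)^n=0$. Hence $u=0$ and $\tilde\varphi=\varphi$. Thus the $\tilde\varphi_j$ also decrease to $\varphi$, and the definition of $DMA(X,\omega)$ gives
$$\mu(U)\le\liminf_j\omega_{\tilde\varphi_j}^n(U)=0,$$
a contradiction. ∎
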